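\documentclass[11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thma}{Theorem}[section]
\newtheorem{lemma}[thma]{Lemma}
\newtheorem{prop}[thma]{Proposition}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\e}{\epsilon}
\newcommand{\N}{\mathcal{N}}
\newcommand{\CLE}{\mathrm{CLE}_4}

\begin{document}

\begin{abstract}
Two independent dimer configurations superimpose to give a collection of loops. We prove that, for drifted weights on the square grid, these loops converge as curves in the scaling window. The macroscopic loops of the limit are absolutely continuous with respect to nested $\CLE$. For a constant drift in the plane the limit is massive. The main tool is an inequality which bounds the relative entropy seen by an exploration in terms of the size of the explored set.
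\end{abstract}

\title{The loops of an off-critical double-dimer model on the square grid}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

A planar lattice model can be studied near its critical point by letting the distance from criticality shrink with the lattice spacing. The limits obtained in such a \emph{scaling window} look critical at short distances and have a finite correlation length. Chhita \cite{Ch} introduced a scaling window for dimers on the square grid and showed that its height fluctuations are not Gaussian. He left open whether the window is related to massive versions of SLE.

The dimer model carries two natural families of random curves. The first consists of the branches of the associated spanning tree, whose off-critical limit is now known \cite{BH}. The second consists of the \emph{double-dimer loops}, which are the level lines of the difference of two independent height functions. This paper constructs their off-critical scaling limit.

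\subsection{Overview of Setup}

Let $0<\delta\le1$ and let $V$ be a smooth function, called the \emph{potential}. Give the edge $uv$ of $\delta\Z^2$ the conductance $e^{V(u)+V(v)}$. We consider two cases.
\begin{itemize}
\item \emph{The half-plane.} The graph is $\delta\Z^2\cap\overline{\HH}$, the real axis is wired, and $V\in C_c^\infty(\HH)$.
\item \emph{The plane.} The graph is $\delta\Z^2$ and $V(z)=\alpha\cdot z$ with $\alpha\in\R^2\setminus\{0\}$.
\end{itemize}
Let $T$ be the weighted spanning tree given by Wilson's algorithm \cite{Wil}, rooted at the real axis or at infinity. Temperley's bijection \cite{KPW} turns $T$ into a dimer configuration $\omega$ on $\frac\delta2\Z^2$. The dimer leaving a vertex $u\in\delta\Z^2$ towards a neighbor $v$ has weight $e^{V(v)-V(u)}$, and all other dimers have weight $1$. The case $V=0$ is the critical model.

In the plane this is the drifted dimer model of \cite{Ch} in its scaling window. By \cite[Theorem 1.1]{Ch} it has the same law as the flipped model whose weights alternate between $e^{\pm\delta\alpha_1/2}$ along horizontal lines and between $e^{\pm\delta\alpha_2/2}$ along vertical lines.

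Let $\P_V$ be the law of two independent copies $(T_1,\omega_1)$ and $(T_2,\omega_2)$, and let $\Gamma^\delta$ be the set of loops of $\omega_1\triangle\omega_2$. Loops are compared in the uniform distance modulo reparametrization. The distance between two collections of loops is the infimum of those $\e$ for which there is a partial matching that covers all loops of diameter greater than $2\e$ and matches loops within distance $\e$. With this distance, the collections having finitely many loops above each positive diameter form a Polish space. In the half-plane we measure this distance after mapping $\HH$ to the unit disc by $z\mapsto(z-i)/(z+i)$.

\subsection{Results}

Write $D(\cdot\|\cdot)$ for relative entropy. The first result concerns the lattice loops themselves, with no coarse graining.

\begin{thma}\label{thm:entropy}
Let $V\in C_c^\infty(\HH)$ and $\e>0$. Let $\nu^{\delta,\e}_V$ be the law under $\P_V$ of the set of all loops of $\Gamma^\delta$ with Euclidean diameter greater than $\e$. Then
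\[
\sup_\delta\Big(D\big(\nu_V^{\delta,\e}\,\|\,\nu_0^{\delta,\e}\big)+D\big(\nu_0^{\delta,\e}\,\|\,\nu_V^{\delta,\e}\big)\Big)<\infty .
\]
\end{thma}

\begin{thma}\label{thm:half}
Let $V\in C_c^\infty(\HH)$. Under $\P_V$, the ensemble $\Gamma^\delta$ converges in law as $\delta\to0$ to a loop ensemble $\Gamma_V$. Its law is the limit as $k\to\infty$ of nested $\CLE$ reweighted by the densities $Z_{k,1}Z_{k,2}$ of \eqref{eq:Z}. For every $\e>0$, the loops of $\Gamma_V$ and of nested $\CLE$ whose images in the disc have diameter greater than $\e$ have mutually absolutely continuous laws.
\end{thma}

For the model of \cite{Ch} we obtain the following.

\begin{thma}\label{thm:plane}
Let $\alpha\ne0$. There is a translation invariant loop ensemble $\Gamma_\alpha$ in the plane such that, for almost every $r>0$, the loops of $\Gamma^\delta$ contained in the disc $B(0,r)$ converge in law to those of $\Gamma_\alpha$. It has the following properties.
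\begin{enumerate}
\item Consider an event depending on the loops in $B(0,r)$ of diameter greater than $\e$. If it is null for nested $\CLE$ in every half-plane containing $\overline{B(0,r)}$, then it is null for $\Gamma_\alpha$.
\item The number $N(z,w)$ of loops surrounding both $z$ and $w$ satisfies $\E N(z,w)\le Ce^{-c|z-w|}$ for $|z-w|\ge2$, where $C,c>0$ depend only on $\alpha$.
\end{enumerate}
\end{thma}

In particular, the loops of $\Gamma_V$ and $\Gamma_\alpha$ are simple, disjoint and of Hausdorff dimension $3/2$. On the other hand, only finitely many loops of $\Gamma_\alpha$ surround the unit disc, whereas whole-plane nested $\CLE$ has infinitely many such loops.

Three questions are left open. We do not prove that $\Gamma_\alpha$ is rotationally invariant. Theorem \ref{thm:plane} concerns bounded loops, and does not exclude that some very long loops become infinite curves in the limit. Finally, absolute continuity is proved for each $\e>0$, and not for the loops of all sizes at once.

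\subsection{Related Results and Motivating Remarks}

Mason \cite{Mas} showed that the two-point function of the height in the scaling window is that of the sine-Gordon field at the free fermion point. Berestycki, Mason and Rey \cite{BMR} proved convergence of the height in bounded domains and identified the limit with this field. Berestycki and Haunschmid-Sibitz \cite{BH} proved that the branches of the tree converge to massive SLE$_2$, in the sense of Makarov and Smirnov \cite{MS}; see also \cite{CW}. These results do not control the loops, because a thin excursion of a loop is invisible to the limiting height field.

At criticality, Kenyon \cite{Ken}, Dub\'edat \cite{Dub} and Basok and Chelkak \cite{BC} studied the topology of the loops relative to marked points. Convergence to nested $\CLE$ as curves was recently proved for the half-plane in the preprint \cite{OA}; see \cite{Li} for the Aztec diamond. All three of our theorems use the result of \cite{OA}. We need only its qualitative statement.

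The absolute continuity in our results is not inherited from the underlying field. The sine-Gordon field at the free fermion point is not locally absolutely continuous with respect to the Gaussian free field (see the discussion in \cite{BMW}). For percolation, the near-critical interface itself is singular with respect to the critical one \cite{NW}. The mechanism here is that each scale contributes a bounded amount of relative entropy per unit area, while the macroscopic loops visit a fraction of the area which is summable over the scales. Proposition \ref{prop:reveal} makes this precise for an arbitrary exploration.

The principle that an adaptive algorithm pays only for what it reads is familiar from the study of Boolean functions \cite{OS,SS}. Running Wilson's algorithm from finer and finer nets is an idea of Schramm \cite{Sch}, and the comparison of free and wired trees comes from \cite{BLPS}. Change of measure for finitely many branches is used in \cite{CW,BH}.

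\subsection{Overview of the Paper}

Section \ref{sec:setup} collects the facts about trees and the critical model that we need. Section \ref{sec:reveal} proves the entropy inequality. Section \ref{sec:arms} shows that macroscopic loops are sparse and proves Theorem \ref{thm:entropy}. Section \ref{sec:window} proves Theorems \ref{thm:half} and \ref{thm:plane}. Constants $C,c>0$ never depend on $\delta$.

\section{Setup}\label{sec:setup}

\subsection{Trees, Dimers and Notation}

The random walk associated with $V$ steps from $u$ to a neighbor $v$ with probability $e^{V(v)-V(u)}/(4m(u))$, where
\begin{equation}\label{eq:m}
m(u)=\frac14\sum_{v\sim u}e^{V(v)-V(u)}=1+\frac{\delta^2}2U(u)+O(\delta^3),\qquad U=\tfrac12\big(\Delta V+|\nabla V|^2\big).
\end{equation}
The likelihood ratio of a path $X_0,\dots,X_N$ with respect to simple random walk is therefore
\begin{equation}\label{eq:LR}
e^{V(X_N)-V(X_0)}\prod_{t<N}m(X_t)^{-1}.
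\end{equation}
In Wilson's algorithm we \emph{attach} a vertex by running this walk from it until it hits the current tree, and adding the loop erasure. The next vertex may be chosen using everything seen so far. The \emph{branch} of a vertex is the path in $T$ from that vertex to the root.

Temperley's bijection matches each vertex of $\delta\Z^2$ with the first edge of its branch. An edge $e\notin T$ forms a cycle with the branches from its two endpoints, together with a segment of $\R$ if necessary. It is matched with the adjacent face lying inside this cycle. (In the plane any two branches merge; see the proof of Lemma \ref{lem:large}.) So the dimer at any point is determined by the branches from the vertices within distance $\delta$ of that point.

We write $Q(z,\rho)$ for a lattice square whose center and half-side are within $\delta$ of $z$ and $\rho$. In the half-plane, squares are assumed not to touch $\R$. For concentric squares $Q'\subset Q$, we say that $T$ has \emph{two arms} in $(Q',Q)$ if it contains two vertex-disjoint paths from $Q'$ to $\partial Q$. The next lemma recovers the dimers from unoriented edges, by a rule which is the same in all our models.

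\begin{lemma}\label{lem:local}
Let $Q_1\supset Q_2\supset Q_3\supset Q_4$ be concentric squares.
\begin{enumerate}
\item If $T$ does not have two arms in $(Q_2,Q_1)$, then the dimers at edges with both endpoints in $\operatorname{int}Q_2$ are determined by the unoriented edges of $T$ in $Q_1$.
\item If in addition $T$ does not have two arms in $(Q_4,Q_3)$, then the dimers at edges with both endpoints in $\operatorname{int}Q_2\setminus Q_3$ are determined by the unoriented edges of $T$ in $Q_1\setminus\operatorname{int}Q_4$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Menger's theorem, some vertex $y\in Q_1\setminus\operatorname{int}Q_2$ lies on every path of $T$ from $Q_2$ to $\partial Q_1$. Such a vertex can be found from the edges in $Q_1\setminus\operatorname{int}Q_2$. The branch from any $v\in\operatorname{int}Q_2$ reaches $y$ without leaving $Q_1$, and up to $y$ it is the unique path from $v$ to $y$ in $T$. These paths give the first edges of the branches and the cycles described above, which proves (1). If $v\notin Q_3$, the path from $v$ to $y$ cannot enter $\operatorname{int}Q_4$ without creating two arms in $(Q_4,Q_3)$. This proves (2).
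\end{proof}

\subsection{The Critical Model}

We use four known results for $V=0$. Heights are normalized so that the difference of the two height functions is
\[
H^\delta=\sum_{\gamma\in\Gamma^\delta}\sigma_\gamma\mathbf 1_{\operatorname{int}\gamma}.
\]
The signs $\sigma_\gamma=\pm1$ record which half of $\gamma$ belongs to $\omega_1$. Given the loops, they are independent and uniform.

\begin{enumerate}
\item[(C1)] In the half-plane, $\Gamma^\delta$ converges in law to nested $\CLE$ \cite{OA}.
\item[(C2)] There are $C,c>0$ such that the tree has two arms in $(Q(z,r),Q(z,R))$ with probability at most $C(r/R)^c$, for $\delta\le r\le R$ \cite{ABNW}. The event is increasing, so the bound for $\Z^2$ implies the bound for the half-plane.
\item[(C3)] Consider the wired tree of a square domain, with the dual tree rooted at a corner. The branches from finitely many points, their merging points and the centered height function converge jointly. The limiting height is the zero boundary Gaussian free field with covariance $\frac1{2\pi^2}\log\frac1{|z-w|}+O(1)$ \cite{LSW,BLR}.
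\item[(C4)] Give the loops of nested $\CLE$ in $\HH$ independent uniform signs. Then $\sum\sigma_\gamma\mathbf 1_{\operatorname{int}\gamma}$ converges in $L^2$, against test functions, to the Gaussian free field with covariance $\pi^{-2}\log(|z-\bar w|/|z-w|)$. The signed loops are a measurable function of this field. This is the coupling of Miller and Sheffield; see \cite{ASW}.
\end{enumerate}

\subsection{Dependence on Boundary Conditions}

\begin{lemma}\label{lem:mix}
Let $Q=Q(z,\rho)$, $M\ge4$ and $\delta\le\rho/M$. Suppose that on $Q$ either $V$ is affine or $\rho\|\nabla V\|_\infty+\rho^2\|\nabla^2V\|_\infty\le1$. Condition on the unoriented edges of $T$ outside $Q$. Then the law of the unoriented edges in $Q(z,\rho/M)$ is within total variation distance $CM^{-2}$ of their law for the wired tree of $Q$. The constant $C$ is universal.
\end{lemma}

\begin{proof}
The conditional law lies stochastically between the wired law $\P^W$ and the free law $\P^F$ of $Q$ \cite{BLPS}. By Strassen's theorem, the distance is at most $\sum_e(\P^F(e\in T)-\P^W(e\in T))$, summed over the edges of the smaller square.

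By Kirchhoff's formula, these two probabilities are the squared norms of the projections of the normalized indicator of $e$ onto gradients of all functions, and of functions vanishing on $\partial Q$. Hence
\[
\P^F(e\in T)-\P^W(e\in T)=\sup_h\frac{c_e(\nabla h(e))^2}{\sum_{f\subset Q}c_f(\nabla h(f))^2},
\]
where $c_f$ are the conductances and $h$ ranges over nonconstant functions harmonic for the network in $\operatorname{int}Q$. Put $n=\rho/\delta$. It suffices to bound the ratio by $Cn^{-2}$ for $e\subset\frac12Q$.

Suppose that $V$ is affine, and let $\mathbf e$ be the lattice vector along $e$. The walk is translation invariant, so $F(u)=e^{V(u)}(h(u+\mathbf e)-h(u))$ satisfies $\frac14\sum_{v\sim u}F(v)=mF(u)$, with $m\ge1$. Thus $F^2$ is subharmonic for simple random walk. The bound follows from the sub-mean value inequality.

In the second case, normalize $V(z)=0$ and give $h$ mean zero on $Q$. The function $g=e^Vh$ satisfies $\frac14\sum_{v\sim u}g(v)=m(u)g(u)$, with $|m-1|\le Cn^{-2}$. The standard interior estimates for the discrete Laplacian and the Poincar\'e inequality give
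\[
\max_{Q/2}\big(|g|+n|\nabla g|\big)\le Cn^{-1}\|g\|_{\ell^2(Q)}\le C\|\nabla h\|_{\ell^2(Q)} .
\]
So $|\nabla h(e)|\le Cn^{-1}\|\nabla h\|_{\ell^2(Q)}$. The conductances are comparable to $1$, and the bound follows.
\end{proof}

\section{Explorations and Relative Entropy}\label{sec:reveal}

\subsection{Attaching Vertices Scale by Scale}

Let $\N_j$ be the set of vertices nearest to the points of $2^{-j}\Z^2$, for $0\le j\le n$. Here $n$ is the least integer with $2^{-n}\le\delta/2$, so that $\N_n$ contains every vertex. In the half-plane, points on or below $\R$ count as already attached.

Fix a bounded set $\Omega$ and $k\ge0$. The \emph{skeleton} $S_k$ is the union of the branches from the points of $\N_k$ within distance $20$ of $\Omega$. We attach these points first, in a fixed order. For $j>k$, we attach $v\in\N_j$ \emph{at level $j$} in two steps:
\begin{enumerate}
\item attach at level $j-1$ all points of $\N_{j-1}$ within distance $7\cdot2^{-j/2}$ of $v$;
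\item run the walk from $v$.
\end{enumerate}
If a vertex $u\in\Omega$ is attached at level $n$, then every point used at level $j$ lies within distance $20\cdot2^{-j/2}$ of $u$. In particular, the points needed at level $k$ belong to the skeleton.

\begin{lemma}\label{lem:walk}
Consider a walk run at level $j>k$ from $v$. Given the past, it leaves $B(v,2^{-j/2})$ before hitting the tree with probability at most $Ce^{-c2^{j/2}}$. The expected number of steps before it hits the tree or leaves this ball is at most $C4^{-j}\delta^{-2}$.
\end{lemma}

\begin{proof}
Every vertex of the ball is within distance $r=6\cdot2^{-j}$ of the current tree, and all components of the tree (with $\R$, in the half-plane) are unbounded. With probability at least $c$, simple random walk makes a circuit around the ball of radius $r$ about its starting point, within distance $Cr$ and within $Cr^2\delta^{-2}$ steps. Such a circuit meets the tree. By \eqref{eq:m} and \eqref{eq:LR}, the same estimate holds for our walk.

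Cut the walk into trials, each ending when it has moved distance $Cr$ or made $Cr^2\delta^{-2}$ steps. Each trial started in the ball hits the tree with probability at least $c$. Leaving the ball requires at least $c2^{j/2}$ trials. Both claims follow.
\end{proof}

There are at most $C4^j$ walks at level $j$. A union bound gives the following form of Schramm's finiteness theorem.

\begin{lemma}\label{lem:finite}
For every $\eta>0$ there is $k$ such that, for all $\delta$, the following holds with probability at least $1-\eta$. After $S_k$ is built, all vertices of $\Omega$ are attached by walks staying within distance $21$ of $\Omega$.
\end{lemma}

\subsection{The Entropy Inequality}

We now work in the half-plane. An \emph{exploration} queries finitely many vertices, one at a time, each chosen from the previous answers. A query returns the branches from that vertex in $T_1$ and $T_2$. The \emph{outcome} is the list of all queries and answers.

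Let $V,V'\in C_c^\infty(\HH)$. Let $\Omega$ be a lattice rectangle with its base on $\R$, containing all points of $\HH$ within distance $2$ of their supports. Let $A$ be the union of $\partial\Omega$ and the queried vertices in $\Omega$. Let $a_j$ be the area of the $21\cdot2^{-j/2}$-neighborhood of $A$.

Define a hybrid law $\P^k_{V,V'}$ by building the two skeletons $S_k$ with the walk of $V$, and completing the trees with the walk of $V'$. We write $D_{\rm out}$ for the relative entropy between laws of the outcome.

\begin{prop}\label{prop:reveal}
There is a constant $C$, depending only on $\Omega$ and $\|V\|_{C^2}$, such that for every exploration and every $k$,
\begin{align}
D_{\rm out}(\P_V\,\|\,\P^k_{V,V'})&\le C\|\nabla(V-V')\|_\infty^2\sum_{k<j\le n}\E_V[a_j],\label{eq:tail}\\
D_{\rm out}(\P_V\,\|\,\P_{V'})&\le C\|\nabla(V-V')\|_\infty^2\Big(1+\sum_{0<j\le n}\E_V[a_j]\Big).\label{eq:full}
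\end{align}
\end{prop}

\begin{proof}
We run Wilson's algorithm for both trees as follows. Build the skeletons, and then attach every vertex of $\partial\Omega$ at level $n$. Answer a query in $\Omega$ by attaching the vertex at level $n$. Answer a query outside $\Omega$ by a single walk. A walk of the last kind stops at the latest on $\partial\Omega$, so it takes no step from $\Omega$. The outcome is a function of the sequence of all steps taken.

At a given vertex, the step distributions for $V$ and $V'$ differ by an exponential tilt whose exponent has oscillation at most $2\delta\|\nabla(V-V')\|_\infty$. By Hoeffding's lemma, their relative entropy is at most $\frac12\delta^2\|\nabla(V-V')\|_\infty^2$. It vanishes outside $\Omega$. The chain rule therefore gives
\begin{equation}\label{eq:chain}
D_{\rm out}(\P_V\,\|\,\P^k_{V,V'})\le\tfrac12\|\nabla(V-V')\|_\infty^2\,\delta^2\,\E_V[\Theta],
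\end{equation}
where $\Theta$ is the number of steps taken from $\Omega$ after the skeletons are built.

From any vertex of $\Omega$, the walk reaches $\R$ within $C\delta^{-2}$ steps with probability at least $c$, by \eqref{eq:LR}. So any walk takes at most $C\delta^{-2}$ steps from $\Omega$ in expectation. By Lemma \ref{lem:walk}, the conditional expected contribution to $\Theta$ of a walk at level $j$ is at most
\[
C\delta^{-2}\big(4^{-j}+e^{-c2^{j/2}}\big)\le C\delta^{-2}4^{-j}.
\]
The walks at level $j$ start from points of $\N_j$ within distance $20\cdot2^{-j/2}$ of $A$, at most once per point and tree. There are thus at most $C4^ja_j$ of them. Hence $\delta^2\E_V[\Theta]\le C\sum_{j>k}\E_V[a_j]$, which proves \eqref{eq:tail}.

For \eqref{eq:full}, take $k=0$ and include in \eqref{eq:chain} the boundedly many walks which build the skeletons.
\end{proof}

If every vertex of $\Omega$ is queried, the sum in \eqref{eq:full} is of order $\log(1/\delta)$. It stays bounded when the queried set is sparse.

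\section{Sparseness of the Loops}\label{sec:arms}

Let $\mathrm{Arm}(z,r,R)$ be the event that a path of $\omega_1\triangle\omega_2$ joins $B(z,r)$ to $\partial B(z,R)$.

\begin{prop}\label{prop:arm}
For every $V\in C_c^\infty(\HH)$ there are $C,c>0$ such that
\begin{equation}\label{eq:arm}
\P_V(\mathrm{Arm}(z,r,R))\le C(r/R)^c\qquad\text{if }\delta\le r\le R\le1\text{ and }B(z,R)\subset\HH .
\end{equation}
\end{prop}

We prove this first for $V=0$, and then use the entropy inequality to pass to general $V$. The link is the following observation.

Let $J$ be a finite union of line segments, and fix a bounded window. The \emph{exploration from $J$} queries the vertices within $2\delta$ of $J$. It then follows every path of $\omega_1\triangle\omega_2$ which meets $J$, until that path closes or leaves the window. It does so by querying the vertices within $\delta$ of the current point.

\begin{lemma}\label{lem:sparse}
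If \eqref{eq:arm} holds for $V$, then the exploration from $J$ satisfies $\E_V[a_j]\le C2^{-cj}$ for $j\le n$. The constants depend only on $V$, $\Omega$ and the part of $J$ within distance $30$ of $\Omega$.
\end{lemma}

\begin{proof}
We may assume that $j$ is large. Put $r=30\cdot2^{-j/2}$. The points near $\Omega$ lying within $2\sqrt r$ of $J\cup\partial\Omega\cup\R$ have total area at most $C\sqrt r$. Any other point $z$ contributes to $a_j$ only if $\mathrm{Arm}(z,r,\sqrt r)$ occurs. Now apply \eqref{eq:arm}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:arm}]
Let $M$ be large and put $Q_i=Q(z,\rho M^{-i})$ for $0\le i\le4$. Let $G(z,\rho)$ be the event that
\begin{itemize}
\item neither tree has two arms in $(Q_2,Q_1)$ or in $(Q_4,Q_3)$, and
\item no path of $\omega_1\triangle\omega_2$ joins $2Q_3$ to the boundary of $\frac12Q_2$.
\end{itemize}
By Lemma \ref{lem:local}, $G(z,\rho)$ depends only on the unoriented edges in $Q_1\setminus\operatorname{int}Q_4$. We claim that $M$, $\rho_0$ and $\delta_0$ can be chosen so that
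\begin{equation}\label{eq:block}
\P_V\big(G(z,\rho)\mid\text{edges of $T_1,T_2$ outside }Q_0\big)\ge\tfrac12\qquad\text{if }\delta/\delta_0\le\rho\le\rho_0 .
\end{equation}

The claim implies the proposition. Indeed, apply it successively at the scales $\rho_i=\frac12\min(R,\rho_0)M^{-5i}$. The event at each scale is determined by edges outside the square $Q_0$ of the next scale. The arm event forces $G(z,\rho_i)$ to fail for at least $c\log(R/r)-C$ of these scales.

To prove the claim, introduce a reference half-plane whose boundary is a lattice line at distance $3\rho+O(\delta)$ below $z$. Give it a potential $W$ which equals $V-V(z)$ on $Q_0$ and is smoothly cut off inside $2Q_0$. For $\rho_0$ small, Lemma \ref{lem:mix} applies to both models. It shows that the left side of \eqref{eq:block} is at least $\P_W(G)-CM^{-2}$.

Now rescale by $1/\rho$. The reference model has mesh $\delta/\rho$ and a fixed geometry. Its potential is supported in a fixed compact set and has gradient $O(\rho)$.

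Suppose first that $V=0$, so that $W=0$. By (C2), the first condition in $G$ holds with probability at least $1-CM^{-c}$. The second holds whenever a loop in $\frac12Q_2\setminus2Q_3$ surrounds $2Q_3$. For nested $\CLE$, such a loop exists with probability tending to $1$ as $M\to\infty$. This follows from Koebe's distortion theorem and the renewal structure of the nested loops around $z$ \cite{SSW}. By (C1), we can fix $M$ and then $\delta_0$ so that $\P_0(G)\ge0.9$ and $CM^{-2}\le0.1$. This proves \eqref{eq:block}, and hence \eqref{eq:arm}, for $V=0$.

For general $V$, keep this $M$ and $\delta_0$. Let $J$ be the union of the boundaries of $Q_1,\dots,Q_4$, $2Q_3$ and $\frac12Q_2$. A path in a tree is contained in the union of the branches from its endpoints. So the exploration from $J$, with window $Q_0$, determines whether $G$ occurs. Lemma \ref{lem:sparse} is now available for the zero potential, and \eqref{eq:full} gives
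\[
D_{\rm out}(\P_0\,\|\,\P_W)\le C\rho^2 .
\]
By Pinsker's inequality, $\P_W(G)\ge0.8$ if $\rho_0$ is small enough. This proves \eqref{eq:block}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:entropy}]
Take a large square window, and let $J$ be the part of the grid of spacing $\e/2$ which lies in it. The exploration from $J$ finds every loop in the window with diameter greater than $\e$. By Proposition \ref{prop:arm} and Lemma \ref{lem:sparse}, the sum in \eqref{eq:full} is bounded under both $\P_V$ and $\P_0$, uniformly in $\delta$ and in the window.

Apply \eqref{eq:full} to the pairs $(V,0)$ and $(0,V)$, and let the window increase to $\HH$. Relative entropy on an increasing family of $\sigma$-algebras converges to that on the $\sigma$-algebra they generate. The theorem follows.
\end{proof}

The same argument, with \eqref{eq:tail} and Pinsker's inequality, gives a further estimate. For the laws of the loops of diameter greater than $\e$,
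\begin{equation}\label{eq:hybrid}
\sup_\delta\ d_{TV}\big(\P_V,\P^k_{V,0}\big)\le C_\e2^{-ck}.
\end{equation}
So the macroscopic loops feel the potential essentially through finitely many branches of the two trees.

\section{Scaling Window}\label{sec:window}

\subsection{Joint Convergence of Trees and Loops at Criticality}

Fix $V\in C_c^\infty(\HH)$ and $\Omega$ as in Section \ref{sec:reveal}. Let $S^\delta_{k,1}$ and $S^\delta_{k,2}$ be the two skeletons.

\begin{lemma}\label{lem:joint}
Under $\P_0$, the triple $(S^\delta_{k,1},S^\delta_{k,2},\Gamma^\delta)$ converges in law, together with the merging points of the branches.
\end{lemma}

\begin{proof}
Let $\Omega'$ be any rectangle with its base on $\R$. Compare $\HH$ with the wired square $(-L,L)\times(0,2L)$, whose dual tree is rooted at a top corner, by using the same walks in both.

By Lemma \ref{lem:finite}, with probability as close to $1$ as we wish, all but a bounded number of the walks needed to attach $\Omega'$ stay near $\Omega'$. The remaining walks reach $\R$ before leaving the square with probability tending to $1$ as $L\to\infty$. On these events the branches, the dimers and $H^\delta$ agree on $\Omega'$ in the two models. The estimates are uniform in $\delta$. So (C3) implies that in $\HH$ the skeletons and $H^\delta$ converge jointly. The limit $H$ of $H^\delta$ is a Gaussian free field with the covariance in (C4).

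By (C1), the skeletons, $H^\delta$ and the signed loops are jointly tight. Consider a subsequential limit $(S_{k,1},S_{k,2},H,\Gamma)$, in which $\Gamma$ is nested $\CLE$ with independent signs. Let $H_\e$ be the sum of $\sigma_\gamma\mathbf 1_{\operatorname{int}\gamma}$ over the loops of diameter greater than $\e$ in the disc. The loops of $\Gamma$ are simple and have zero area. Hence $H_\e$ is the limit of its discrete counterpart, for almost every $\e$.

Reversing the signs of all the other loops preserves the discrete law. So $(H_\e,H-H_\e)$ and $(H_\e,H_\e-H)$ have the same law. For a test function $f$, it follows that
\[
\E\big[(H-H_\e)(f)^2\big]=\E\big[H(f)^2\big]-\E\big[H_\e(f)^2\big].
\]
The right side tends to $0$ as $\e\to0$, by (C4). Therefore $H$ is the field built from the signed loops, and by (C4) again $\Gamma$ is a fixed measurable function of $H$. This determines the joint law of the subsequential limit.
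\end{proof}

\subsection{The Likelihood Ratio of a Skeleton}

Let $x_1,\dots,x_N$ be the starting points of $S_k$. In the $i$th tree, let $y_{l,i}$ be the point where the branch from $x_l$ meets the earlier branches or $\R$. Let $\mathcal L_1,\mathcal L_2$ be Poisson processes whose intensity is the oriented Brownian loop measure in $\HH$, independent of each other and of the limit in Lemma \ref{lem:joint}. With $U$ as in \eqref{eq:m}, put
\begin{equation}\label{eq:Z}
Z_{k,i}=\exp\Bigg(\sum_{l=1}^N\big(V(y_{l,i})-V(x_l)\big)-\sum_{\ell\in\mathcal L_i:\ \ell\cap S_{k,i}\ne\emptyset}\int U(\ell(t))\,dt\Bigg).
\end{equation}
Let $Z^\delta_{k,i}$ be the product of the ratios \eqref{eq:LR} over the $N$ walks which build $S^\delta_{k,i}$.

\begin{lemma}\label{lem:Z}
Under $\P_0$, the triple $(\Gamma^\delta,Z^\delta_{k,1},Z^\delta_{k,2})$ converges in law to $(\Gamma,Z_{k,1},Z_{k,2})$. The variables $Z^\delta_{k,1}Z^\delta_{k,2}$ are uniformly integrable.
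\end{lemma}

\begin{proof}
Drop the indices $k$ and $i$, let $K=\operatorname{supp}V$, and give each step duration $\delta^2/2$. By \eqref{eq:m} and \eqref{eq:LR},
\[
\log Z^\delta=\sum_l\big(V(y^\delta_l)-V(x_l)\big)-\int U(X_t)\,dt+o(1)
\]
in probability, where the integral runs over all $N$ walks.

The steps of these walks are the steps of $S^\delta$ and those of the erased loops. Given the trees, the erased loops have the same occupation measure, in law, as the loops meeting $S^\delta$ in an independent random walk loop soup in $\HH$ \cite[Chapter 9]{LL}. We treat three contributions.

\emph{The skeleton.} A branch passing near a point far from $x_1,\dots,x_N$ and from $\R$ creates two arms. So (C2) gives
\begin{equation}\label{eq:thin}
\E\big[\text{area of }\{z:\operatorname{dist}(z,K)\le1,\ \operatorname{dist}(z,S^\delta)\le s\}\big]\le Cs^c,\qquad s\ge\delta .
\end{equation}
In particular, the steps of $S^\delta$ contribute $o(1)$ to the integral.

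\emph{Short loops.} A walk returns to its starting point $u$ after $p$ steps with probability at most $C/p$. To meet $S^\delta$, either the resulting bridge has diameter greater than $(p\delta^2)^{1/3}$, or $u$ is within this distance of $S^\delta$. Use the Gaussian tail bound for the first possibility and \eqref{eq:thin} for the second. The expected time spent in $K$ by loops of duration at most $t$ which meet $S^\delta$ is then at most
\[
C\sum_{p\le2t/\delta^2}p^{-1}(p\delta^2)^c\le Ct^c .
\]
The same bound holds in the continuum. In particular, the second sum in \eqref{eq:Z} converges absolutely.

\emph{Long loops.} Realize the convergence in Lemma \ref{lem:joint} almost surely. Independently, couple the loop soups as in \cite{LT}, so that in bounded regions the loops of duration greater than $t$ correspond and converge uniformly. The loops in $\HH$ which meet $K$ and leave $B(0,R)$ have total mass tending to $0$ as $R\to\infty$, uniformly in $\delta$. So only finitely many loops need be considered.

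Almost surely, each of these Brownian loops either stays at positive distance from $S$, or makes arbitrarily small circuits around a point of $S$. In the second case its discrete approximations eventually meet $S^\delta$. Similarly, a Brownian loop which touches $\R$ crosses it. The contributions of the long loops therefore converge. Letting $t\to0$ proves the convergence in law.

Finally, $\E_0[Z^\delta\log Z^\delta]$ is the relative entropy of the $N$ walks. It is bounded by $CN$, as in the proof of Proposition \ref{prop:reveal}. The two trees are independent, so the product $Z^\delta_{k,1}Z^\delta_{k,2}$ satisfies a bound of the same kind. This gives uniform integrability.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:half}]
The hybrid law $\P^k_{V,0}$ is obtained from $\P_0$ by the density $Z^\delta_{k,1}Z^\delta_{k,2}$. By Lemma \ref{lem:Z}, the law of $\Gamma^\delta$ under $\P^k_{V,0}$ converges to the law $\mathbb Q_k$ of $\Gamma$ reweighted by $Z_{k,1}Z_{k,2}$.

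The map from $\HH$ to the disc is Lipschitz. So deleting the loops of Euclidean diameter at most $\e$ moves an ensemble by at most $C\e$. By \eqref{eq:hybrid}, the Prokhorov distance between the laws of $\Gamma^\delta$ under $\P_V$ and $\P^k_{V,0}$ is at most $C\e+C_\e2^{-ck}$, uniformly in $\delta$. Choose first $\e$ and then $k$. It follows that the laws under $\P_V$ form a Cauchy family as $\delta\to0$, and that their limit is $\lim_k\mathbb Q_k$.

For all but countably many $\e$, restriction to the loops of diameter greater than $\e$ in the disc is almost surely continuous under both limiting laws. Relative entropy is lower semicontinuous under weak convergence. So by Theorem \ref{thm:entropy}, both relative entropies between the restricted limits are finite. This gives mutual absolute continuity for these $\e$, and hence for all $\e$.
\end{proof}

\subsection{The Drifted Model in the Plane}

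To compare the plane with the half-plane we need the analogue of (C2) at large distances.

\begin{lemma}\label{lem:large}
Let $V(z)=\alpha\cdot z$ with $\alpha\ne0$, and let $r,\eta>0$. There is $R$ such that, for small $\delta$, the tree has two arms in $(Q(0,r),Q(0,R))$ with probability at most $\eta$.
\end{lemma}

\begin{proof}
We first show that two given branches merge at bounded distance. Let $X$ and $Y$ be independent walks from two fixed points. Use coordinates $(s,w)$ parallel and perpendicular to $\alpha$. Consider the event that
\begin{itemize}
\item $X$ has $|w|<\sqrt L$ whenever $L\le s\le2L$, and
\item $Y$ passes from $w<-\sqrt L$ to $w>\sqrt L$ while $L<s<2L$.
\end{itemize}
On this event $Y$ meets the loop erasure of $X$, since the two paths cross a rectangle in different directions.

The walks converge to Brownian motions with drift $\alpha$. For these, the probability of the event is bounded below as $L\to\infty$. By the zero--one law it occurs for infinitely many dyadic $L$. Also, the walks are transient, uniformly in $\delta$. So the distance within which the two branches merge is tight as $\delta\to0$. For fixed $\delta$, the same argument with the central limit theorem shows that they merge almost surely.

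Now apply Lemma \ref{lem:finite} with $\Omega=Q(0,r)$. With high probability, each branch from $\Omega$ joins one of boundedly many branches within distance $21$ of $\Omega$. These branches all join the first one inside a bounded square. Let $y$ be the vertex of the first branch which follows its last visit to that square. We obtain $R_1$ such that, with probability at least $1-\eta/2$,
\begin{equation}\label{eq:merge}
\text{every branch from $Q(0,r)$ reaches $y$ without leaving $Q(0,R_1)$.}
\end{equation}

The dual of $T$ is the free spanning forest for the reciprocal conductances \cite{BLPS}. These are the conductances of the potential $-\alpha\cdot z$ on the dual lattice. By the proof of Lemma \ref{lem:mix}, the free and wired forests coincide, so the previous paragraph applies to the dual tree. Thus there is $R_2$ such that, with probability at least $1-\eta/2$, any two faces in $Q(0,R_1+2)$ are joined by the dual tree inside $Q(0,R_2)$.

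On this event, let $u\in Q(0,R_1)$. The edge dual to the first edge of the branch from $u$ closes a dual cycle inside $Q(0,R_2)$. This cycle surrounds every vertex whose branch passes through $u$.

Finally, consider a path in $T$ from $Q(0,r)$ which avoids $y$. It follows a branch up to some vertex $u\in Q(0,R_1)$, by \eqref{eq:merge}, and afterwards visits only vertices whose branches pass through $u$. So it stays in $Q(0,R_2)$. Every path from $Q(0,r)$ to $\partial Q(0,R_2+2)$ therefore contains $y$, and there are not two arms.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:plane}]
Fix $r,\eta>0$, and take $R$ from Lemma \ref{lem:large} for the square $Q(0,r+2)$. Let $\rho=MR$. Consider a half-plane whose boundary lies at distance $3\rho+O(\delta)$ below the origin, with a compactly supported potential equal to $\alpha\cdot z$ on $Q(0,\rho)$.

For $M$ large, Lemma \ref{lem:mix} couples the plane and half-plane trees so that their unoriented edges agree in $Q(0,R)$ with probability at least $1-\eta$. By Lemmas \ref{lem:large} and \ref{lem:local}, the two pairs of dimer configurations then agree in $B(0,r)$ with probability at least $1-4\eta$, for all small $\delta$.

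Use a countable family of such half-plane models, with $\eta\to0$ and $r\to\infty$. For all but countably many $r$, Theorem \ref{thm:half} gives convergence of the loops contained in $B(0,r)$ in each of them. The loops of the plane model in $B(0,r)$ therefore converge as well. Their limit is the limit in total variation of the half-plane limits.

These laws are consistent in $r$ and define $\Gamma_\alpha$. Translation invariance follows from the $\delta\Z^2$-periodicity of the discrete model. Property (1) follows from the absolute continuity in Theorem \ref{thm:half}, because null events are preserved under limits in total variation.

For (2), use the flipped weights. For fixed $\delta$ this model is in the gaseous phase. So all components of $\omega_1\triangle\omega_2$ are finite, and the expected number of loops around a face is finite \cite{KOS}. The independence of the signs gives $\E N^\delta(z,w)=\E[H^\delta(z)H^\delta(w)]$, where $N^\delta$ counts discrete loops.

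An entry of the inverse Kasteleyn matrix is a discrete derivative of the massive Green's function, plus $O(\delta)$ times that function \cite[Section 4]{Ch}. The standard bounds for this Green's function show that the entry is at most $C\delta e^{-c|b-b'|}$ for vertices $b,b'$ at distance at least $1/2$. By the determinantal formula for edge probabilities,
\[
\big|\operatorname{Cov}(\mathbf 1_{e\in\omega},\mathbf 1_{f\in\omega})\big|\le C\delta^2e^{-c|e-f|},\qquad|e-f|\ge1 .
\]

Draw two rays from $z$ and $w$, pointing away from each other and parallel to the axis along which $z$ and $w$ are farther apart. Let $z'$ and $w'$ be points on these rays. Height differences are signed sums of dimer indicators, so summing along the rays gives
\[
\Big|\E\big[(H^\delta(z)-H^\delta(z'))(H^\delta(w)-H^\delta(w'))\big]\Big|\le Ce^{-c|z-w|}.
\]
Let $z',w'\to\infty$ with $\delta$ fixed. The expected number of loops around a face which have diameter greater than $L$ tends to $0$ as $L\to\infty$. So the three terms involving $z'$ or $w'$ vanish, and $\E N^\delta(z,w)\le Ce^{-c|z-w|}$. A loop of $\Gamma_\alpha$ surrounding $z$ and $w$ is the limit of discrete loops which do so. Fatou's lemma now gives (2).
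\end{proof}

\end{document}
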